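\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Av}{\mathbf{E}}
\title{Minimal surfaces of arbitrary genus in pinched spheres of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be a compact simply connected Riemannian manifold of sufficiently large dimension $n$ whose sectional curvatures satisfy
$$3/10 \leq K \leq 1.$$
Then every closed minimal surface in $M$, whatever its genus, has Morse index at least $cn$, where $c>0$ is a universal constant. So does every nonconstant harmonic map from a closed manifold into $M$. Lawson and Simons conjectured instability when $1/4<K\leq 1$. We reach every pinching constant greater than $1/4$, in large dimensions, when the mean distance function of $M$ is nearly constant.
\end{abstract}

\section{Introduction}

Let $N$ and $M$ be closed Riemannian manifolds, with $\dim M=n$. A smooth map $f:N\rightarrow M$ is {\em harmonic\/} if it is critical for the energy
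$$E(f)=\frac12\int_N|df|^2 .$$
At a harmonic map the second variation is the quadratic form
\begin{equation}
d^2E(f)(Y,Y)=\int_N\sum_i\left[\,|\nabla_{e_i}Y|^2-\langle R(Y,df(e_i))df(e_i),Y\rangle\right] \label{E:second}
\end{equation}
on sections $Y$ of $f^*TM$, where $(e_i)$ is an orthonormal frame on $N$. The {\em Morse index\/} of $f$ is the largest dimension of a space on which this form is negative definite, and $f$ is {\em stable\/} if its index is zero. A nonconstant conformal harmonic map from a surface is a {\em minimal surface\/}. It may have branch points, and it need not be orientable. We call $M$ {\em $\delta$-pinched\/} if its sectional curvatures satisfy $\delta\leq K\leq 1$.

Morse theory for minimal surfaces rests on lower bounds for the index. For two-spheres these bounds are well understood. Micallef and Moore \cite{MM} obtained them from positive isotropic curvature, and Chow and Wang \cite{CW} recently found the sharp form. Moore and Ream \cite{MR} showed that the index is at least $n-2$ under a condition implied by strict $1/4$-pinching, and used this to control bubbling and to count minimal two-spheres.

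These arguments need holomorphic sections of the normal bundle. Such sections always exist over $S^2$, but may fail to exist in higher genus. Positive isotropic curvature still restricts stable tori \cite{FS}, and it excludes surfaces all of whose covers are stable \cite{LW}. For stability itself the basic question is much older. Simons \cite{Si} and Lawson and Simons \cite{LS} proved that the round sphere carries no stable minimal submanifolds, currents or varifolds, and the second paper proposed the following.

\vskip .1in
\noindent
{\bf Conjecture (Lawson and Simons).} {\sl The same is true of every compact simply connected Riemannian manifold with $1/4<K\leq1$.}

\vskip .1in
\noindent
The constant cannot be lowered, because complex curves in ${\mathbb C}P^m$ are stable. Leung \cite{Le} showed that no nonconstant harmonic map into a round sphere of dimension at least three is stable, so the same question arises for harmonic maps.

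Early work on surfaces is due to Aminov \cite{Am}. Howard \cite{Ho} proved instability of varifolds and harmonic maps under a pinching condition depending on the dimension. The best constants independent of the dimension that we know of are $0.83$ for harmonic maps, due to Okayasu \cite{Ok}, and $0.77$ for minimal submanifolds, due to Shen and Xu \cite{SX}. Smaller constants are known for special metrics, such as conformally round ones \cite{FT} and Berger metrics \cite{TU}.

We show that in large dimensions instability holds for all metrics with a pinching constant close to the conjectured one, and that the index grows linearly with $n$, as it does for two-spheres.

\vskip .1in
\noindent
{\bf Theorem~1.1.} {\sl There are constants $n_0$ and $c>0$ such that, if $M$ is a compact simply connected $3/10$-pinched manifold of dimension $n\geq n_0$, each of the following has Morse index at least $cn$:
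\begin{enumerate}
\item any closed minimal surface in $M$, for either energy or area;
\item any nonconstant harmonic map from a closed Riemannian manifold to $M$;
\item any nonzero stationary varifold of dimension one or two in $M$.
\end{enumerate}}

\noindent
The index of a varifold refers to the second variation of mass along smooth vector fields on $M$. The constants do not depend on the genus, the area or the domain. All three statements come from a single one about measures on the unit tangent bundle $UM$.

\vskip .1in
\noindent
{\bf Definition.} A nonzero finite Borel measure $\mu$ on $UM$ is {\em balanced\/} if
\begin{equation}
\int_{UM}\nabla^2\psi(e,e)\,d\mu(e)=0\quad\hbox{for every }\psi\in C^\infty(M). \label{E:balanced}
\end{equation}
Its {\em index form\/} is defined on smooth vector fields $V$ on $M$ by
$$I_\mu(V)=\int_{UM}\left[\,|\nabla_eV|^2-\langle R(V,e)e,V\rangle\right]d\mu(e).$$

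\vskip .1in
\noindent
{\bf Main Theorem~1.2.} {\sl There are constants $n_0$ and $c>0$ such that, if $M$ is a compact simply connected $3/10$-pinched manifold of dimension $n\geq n_0$ and $\mu$ is balanced, then $I_\mu$ is negative definite on a space of dimension at least $cn$.}

\vskip .1in
\noindent
The gap between $3/10$ and $1/4$ has only one source in our argument, namely the variation of the {\em mean distance function\/}
$$\rho(y)=\frac1{\hbox{vol}(M)}\int_M d(x,y)\,d\hbox{vol}(x).$$
When this variation is small the gap disappears.

\vskip .1in
\noindent
{\bf Theorem~1.3.} {\sl For every $\delta\in(1/4,1]$ there are positive constants $n_0$, $c$ and $\theta$ such that the conclusions of Theorems~1.1 and 1.2 hold for every compact simply connected $\delta$-pinched manifold of dimension $n\geq n_0$ with $\max\rho-\min\rho\leq\theta$.}

\vskip .1in
\noindent
For minimal submanifolds of higher dimension we need a bound on the second fundamental form $A$, although the bound is allowed to grow with $n$.

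\vskip .1in
\noindent
{\bf Theorem~1.4.} {\sl There is a constant $\theta>0$ with the following property. Let $M$ be as in Theorem~1.1, and let $S$ be a closed immersed minimal submanifold of dimension $1\leq p\leq\theta n$ such that
$$\int_S|A|^2\leq\theta\,pn\,\hbox{\rm vol}(S).$$
Then $S$ is unstable. The bound on $A$ holds whenever $S$ has nonnegative total scalar curvature.}

\vskip .1in
\noindent
The index estimates for two-spheres need only {\em pointwise\/} pinching, that is, $\min K>\delta\max K>0$ at each point separately. Our proof uses the injectivity radius, and for general domains some global hypothesis is unavoidable.

\vskip .1in
\noindent
{\bf Proposition~1.5.} {\sl For every odd $n\geq3$ and every $\delta\in(0,1)$, some pointwise $\delta$-pinched metric on $S^n$ has a stable closed geodesic.}

\vskip .1in
\noindent
We do not settle the conjecture. Three cases are left open: general metrics with $1/4<\delta<3/10$, small dimensions $n$, and general submanifolds of dimension at least three.

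Averaging the second variation over a family of gradient fields is the method of \cite{LS}, and Howard \cite{Ho} built such fields from distance functions. We add three things.
\begin{itemize}
\item We subtract the mean from the gradient fields and normalize them. The error is then the {\em variance\/} of the Hessian of the distance, rather than its size.
\item We use concentration of measure, in the form given by Gromov and Milman \cite{GM}. It shows that almost all points lie at nearly the same distance from a given point, and that this distance is less than the injectivity radius.
\item The variance is bounded in terms of the {\em mean\/} Hessian, and (\ref{E:balanced}) determines the integral of the mean Hessian.
\end{itemize}

In \S\ref{S:balanced} we deduce Theorem~1.1 from the Main Theorem. We study the mean distance in \S\ref{S:distance} and construct the test fields in \S\ref{S:fields}. In \S\ref{S:index} we reduce the index estimate to an inequality in one variable, which is verified in \S\ref{S:constants}. Theorem~1.4 and Proposition~1.5 are proved in \S\ref{S:higher} and \S\ref{S:pointwise}.

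\section{Balanced measures}
\label{S:balanced}

Let $f:N\rightarrow M$ be a nonconstant harmonic map. To each unit vector $v\in TN$ with $df(v)\neq0$ assign the point $df(v)/|df(v)|$ of $UM$, with weight $|df(v)|^2$. Pushing forward a suitable constant multiple of the Liouville measure of $N$ with this weight gives a measure $\mu$ such that
$$\int_{UM}B(e,e)\,d\mu=\int_N\hbox{trace}(f^*B)$$
for every symmetric two-tensor $B$ on $M$. Since $f$ is harmonic, we have $\Delta(\psi\circ f)=\hbox{trace}(f^*\nabla^2\psi)$, so $\mu$ is balanced. Comparison with (\ref{E:second}) shows that
$$d^2E(f)(V\circ f,V\circ f)=I_\mu(V).$$

Next consider a nonzero stationary varifold of dimension $p$. Replace each of its $p$-planes by the uniform measure of mass $p$ on the unit sphere of that plane. The resulting measure $\mu$ is balanced, because the first variation along $\nabla\psi$ vanishes.

Let $\phi_t(y)=\exp_y(tV(y))$. If $p=1$ or $2$, the Jacobian of $\phi_t$ on a plane with orthonormal basis $(e_i)$ is at most
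$$1-\frac p2+\frac12\sum_{i=1}^p|d\phi_t(e_i)|^2,$$
with equality at $t=0$. By the Jacobi equation, the second derivative of this expression at $t=0$ is
$$\sum_i\left[\,|\nabla_{e_i}V|^2-\langle R(V,e_i)e_i,V\rangle\right].$$
So the second variation of mass along $V$ is at most $I_\mu(V)$.

A minimal surface is a harmonic map, and it also defines a stationary two-dimensional varifold. Therefore Theorem~1.1 follows from the Main Theorem, and it suffices to prove Theorem~1.3 for balanced measures.

\section{The mean distance}
\label{S:distance}

From here through \S\ref{S:higher}, $M$ is compact, simply connected and $\delta$-pinched, where $1/4<\delta\leq1$. We set
$$\lambda=\sqrt\delta,\qquad r_*=\frac\pi{2\lambda}<\pi,\qquad\varepsilon=\frac1{\sqrt n}.$$
The letter $C$ and the symbol $O(\cdot)$ refer to constants depending only on $\delta$, and $n$ is always large in terms of $\delta$. Tensors are measured in the operator norm. We write $\Av$ for the average over $x\in M$ with respect to volume, and $r=d(x,y)$. Thus $\rho(y)=\Av\,r$. Unless stated otherwise, derivatives are taken in $y$.

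We use three standard facts.
\begin{enumerate}
\item The injectivity radius of $M$ is at least $\pi$ \cite{CG}, \cite{KS}.
\item For $0<r<\pi$, the comparison theorems \cite{CE} give
\begin{equation}
\cot r\,(g-dr^2)\leq\nabla^2r\leq\lambda\cot(\lambda r)\,(g-dr^2),\qquad|\nabla_x\nabla_yr|\leq\frac1{\sin r}. \label{E:comparison}
\end{equation}
For the last inequality, note that $\nabla_x\nabla_yr$ sends the value $J(0)$ of a normal Jacobi field with $J(r)=0$ to $J'(r)$. Rauch's theorem gives $|J(0)|\geq\sin r\,|J'(r)|$.
\item By Lichnerowicz's theorem the first nonzero eigenvalue of $M$ is at least $n\delta$. Hence every $L$-Lipschitz function $F$ of $x$ satisfies
\begin{equation}
\Av\,(F-\Av F)^2\leq\frac{L^2}{n\delta}. \label{E:poincare}
\end{equation}
\end{enumerate}
In particular
\begin{equation}
\Av\,(r-\rho(y))^2\leq C\varepsilon^2\quad\hbox{for every }y\in M. \label{E:concentration}
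\end{equation}

\vskip .1in
\noindent
{\bf Lemma~3.1.} {\sl At every point of $M$,
$$\frac\pi2-C\varepsilon\leq\rho\leq r_*+C\varepsilon.$$}

\noindent
Proof: Fix $y$ and regard $r$ as a function of $x$. We have $r\leq\pi/\lambda$, and the Laplacian comparison theorem gives
$$\Delta\cos\lambda r\geq-n\delta\cos\lambda r$$
on all of $M$ in the sense of distributions. Integration yields $\Av\cos\lambda r\geq0$. By (\ref{E:concentration}) we get $\cos\lambda\rho\geq-C\varepsilon$, which is the upper bound.

For $r<\pi$, the first inequality of (\ref{E:comparison}) gives $\Delta\cos r\leq-n\cos r$. Integrate this over the ball $B_t(y)$ and let $t\rightarrow\pi$. The boundary term $-\sin t\cdot\hbox{area}(\partial B_t)$ tends to zero, so $\int_{B_\pi}\cos r\leq0$. Hence $\Av\cos(\min(r,\pi))\leq0$, and (\ref{E:concentration}) gives the lower bound. QED

\section{The test fields}
\label{S:fields}

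Fix numbers $r_*<r_1<r_2<\pi$, and a smooth function $\chi$ on $[0,\infty)$ which equals $\cos\lambda r$ on $[0,r_1]$ and is constant on $[r_2,\infty)$. These choices depend only on $\delta$. Put
$$\varphi_x(y)=\chi(d(x,y)).$$
This function is smooth on $M\times M$. Since $|\chi'(r)|\leq C\sin r$ on $[0,r_2]$, it follows from (\ref{E:comparison}) that
\begin{equation}
|\varphi_x|+|\nabla\varphi_x|+|\nabla^2\varphi_x|+|\nabla_x\nabla_y\varphi_x|\leq C. \label{E:bounds}
\end{equation}
By Lemma~3.1, (\ref{E:concentration}) and Chebyshev's inequality,
\begin{equation}
\hbox{for each $y$, the points $x$ with $r>r_1$ fill a fraction at most $C\varepsilon^2$ of $M$.} \label{E:tail}
\end{equation}
So the cut locus will contribute only to error terms.

We now define
$$u=\Av\,\varphi_x,\qquad W_x=\nabla\varphi_x-\nabla u,\qquad\omega=\Av\,|W_x|^2 .$$
For a unit vector $e$ and for $0<r<\pi$ we also set
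$$z(e)=\nabla^2u(e,e)+\delta u,\qquad\zeta(r)=\delta\cos\lambda r-\lambda\sin\lambda r\,\cot r .$$

\vskip .1in
\noindent
{\bf Lemma~4.1.} {\sl At every point of $M$ and for every unit vector $e$, with $z=z(e)$:
\begin{enumerate}
\item $u=\cos\lambda\rho+O(\varepsilon)$ and $-C\varepsilon\leq z\leq C$;
\item $\omega=\delta(1-u^2)-|\nabla u|^2+O(\varepsilon)$;
\item $\Av\,\langle W_x,e\rangle^2\leq C/n$;
\item $\Av\,|\nabla_eW_x|^2\leq\zeta(\rho)z-z^2+C\varepsilon$.
\end{enumerate}}

\noindent
Proof: Consider the symmetric endomorphisms
$$Z_x=\nabla^2\varphi_x+\delta\varphi_x\,g,\qquad Z=\Av\,Z_x,$$
so that $z=\langle Ze,e\rangle$. Where $0<r\leq r_1$ we have
$$Z_x=\lambda\sin\lambda r\left[\lambda\cot(\lambda r)\,(g-dr^2)-\nabla^2r\right].$$
There (\ref{E:comparison}) gives
\begin{equation}
0\leq Z_x\leq\zeta(r),\qquad\hbox{and hence}\qquad|Z_xe|^2\leq\zeta(r)\langle Z_xe,e\rangle. \label{E:square}
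\end{equation}
Together with (\ref{E:concentration}), (\ref{E:bounds}) and (\ref{E:tail}), this proves assertion 1.

Where $r\leq r_1$ we also have $|\nabla\varphi_x|^2=\delta(1-\varphi_x^2)$. By (\ref{E:poincare}), $\Av(\varphi_x-u)^2\leq C\varepsilon^2$. Since $\omega=\Av|\nabla\varphi_x|^2-|\nabla u|^2$, assertion 2 follows.

The function $x\mapsto\langle\nabla\varphi_x(y),e\rangle$ is $C$-Lipschitz by (\ref{E:bounds}). Assertion 3 is (\ref{E:poincare}) for this function.

Finally, $\nabla_eW_x=(Z_x-Z)e-\delta(\varphi_x-u)e$, so
$$\Av\,|\nabla_eW_x|^2=\Av\,|Z_xe|^2-|Ze|^2+O(\varepsilon).$$
The function $\zeta$ is Lipschitz on $(0,r_1]$. Thus (\ref{E:square}), (\ref{E:concentration}) and (\ref{E:tail}) give $\Av|Z_xe|^2\leq\zeta(\rho)z+C\varepsilon$. Since $|Ze|^2\geq z^2$, assertion 4 follows. QED

\vskip .1in
\noindent
We also need to know that subtracting the mean has not made the fields too small. Call a number $\rho_0\in[\pi/2,r_*]$ {\em admissible\/} if $\rho_0\leq\max(\pi/2,\min\rho)$. The value $\rho_0=\pi/2$ is always admissible. We put
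$$\omega_0=\delta\sin^2\lambda\rho_0\geq\delta/2 .$$

\vskip .1in
\noindent
{\bf Lemma~4.2.} {\sl If $\rho_0$ is admissible, then $\omega\geq\omega_0-C\varepsilon$ everywhere on $M$.}

\vskip .1in
\noindent
Proof: By Lemmas~3.1 and 4.1, $u\leq\cos\lambda\rho_0+C\varepsilon$ on all of $M$. Fix $y$, and let $\gamma$ be a unit speed geodesic from $y$ in the direction of $\nabla u(y)$, or in any direction if this gradient vanishes. The geodesic need not be minimizing.

The function $h=u\circ\gamma$ satisfies $h''+\delta h=z(\gamma')\geq-C\varepsilon$. For $0\leq t\leq\pi/\lambda$ we therefore have
\begin{align*}
h(t)&=u(y)\cos\lambda t+\frac{|\nabla u(y)|}\lambda\sin\lambda t+\int_0^t\frac{\sin\lambda(t-s)}\lambda\,(h''+\delta h)(s)\,ds\\
&\geq u(y)\cos\lambda t+\frac{|\nabla u(y)|}\lambda\sin\lambda t-C\varepsilon .
\end{align*}
Maximizing the last line over these values of $t$ gives
$$\left(u^2+|\nabla u|^2/\delta\right)^{1/2}\leq\cos\lambda\rho_0+C\varepsilon .$$
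Now apply assertion 2 of Lemma~4.1. QED

\section{Morse index estimates}
\label{S:index}

Fix an admissible $\rho_0$, and real numbers $a,b$ bounded in terms of $\delta$, such that the function $\eta=a+bu$ is positive on $M$. Our test fields are
\begin{equation}
V_x=\eta\,\omega^{-1/2}\,W_x. \label{E:fields}
\end{equation}
They are smooth. By Lemmas~4.1 and 4.2 they satisfy
\begin{equation}
\Av\,|V_x|^2=\eta^2,\qquad\Av\,\langle V_x,e\rangle^2\leq\frac Cn\quad\hbox{for every unit vector }e. \label{E:covariance}
\end{equation}
Write $t_+=\max(t,0)$, and define a function of one variable by
\begin{equation}
\Theta(r)=\frac{\big(\zeta(r)\,(a+b\cos\lambda r)-b\,\omega_0\big)_+^2}{4\omega_0}-\delta a\,(a+b\cos\lambda r). \label{E:Theta}
\end{equation}

\vskip .1in
\noindent
{\bf Proposition~5.1.} {\sl For every balanced measure $\mu$,
$$\Av\int_{UM}\left[\,|\nabla_eV_x|^2-\delta|V_x|^2\right]d\mu\leq\int_{UM}\left[\Theta(\rho)+C\varepsilon\right]d\mu .$$}

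\noindent
Proof: Let $\widehat W_x=\omega^{-1/2}W_x$, so that $\Av|\widehat W_x|^2=1$. Differentiating this identity gives $\Av\langle\widehat W_x,\nabla_e\widehat W_x\rangle=0$. Consequently
$$\Av\,|\nabla_eV_x|^2=(\nabla_e\eta)^2+\eta^2\,\Av\,|\nabla_e\widehat W_x|^2 .$$
Moreover,
$$\Av\,|\nabla_e\widehat W_x|^2=\frac{\Av\,|\nabla_eW_x|^2}\omega-\frac{(\nabla_e\omega)^2}{4\omega^2}\leq\frac{\zeta(\rho)z-z^2}{\omega_0}+C\varepsilon .$$
In the last step we used assertion 4 of Lemma~4.1 and Lemma~4.2, together with the fact that $\Av|\nabla_eW_x|^2$ is nonnegative and bounded.

We now use the hypothesis on $\mu$. Since $\nabla^2\eta(e,e)=b(z-\delta u)$, equation (\ref{E:balanced}) with $\psi=\eta^2/2$ reads
$$\int(\nabla_e\eta)^2\,d\mu=\int b\eta\,(\delta u-z)\,d\mu .$$
We also have $\delta bu\eta-\delta\eta^2=-\delta a\eta$. So the left side of the proposition is at most
$$\int\left[\frac{\big(\zeta(\rho)\eta-b\omega_0\big)\,\eta z-(\eta z)^2}{\omega_0}-\delta a\eta+C\varepsilon\right]d\mu .$$
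Here $\eta z\geq-C\varepsilon$. Maximizing over $\eta z$ bounds the fraction by
$$\frac{\big(\zeta(\rho)\eta-b\omega_0\big)_+^2}{4\omega_0}+C\varepsilon .$$
Since $u=\cos\lambda\rho+O(\varepsilon)$, the proposition follows. QED

\vskip .1in
\noindent
A negative average gives one unstable direction. The second part of (\ref{E:covariance}) says that no single direction carries more than $C/n$ of the variance, and this gives many.

\vskip .1in
\noindent
{\bf Proposition~5.2.} {\sl Suppose that $\Theta(\rho)\leq-\kappa<0$ everywhere on $M$. If $n$ is large in terms of $\delta$ and $\kappa$, then for every balanced $\mu$ the form $I_\mu$ is negative definite on a space of dimension at least $\kappa n/C$.}

\vskip .1in
\noindent
Proof: Normalize $\mu$ to have mass one. Let ${\mathcal H}$ be the $L^2$ space of the normalized volume of $M$. For $h\in{\mathcal H}$ consider the smooth vector field $V^h=\Av[h(x)V_x]$, and put
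$$P(h)=\int\left[\,|\nabla_eV^h|^2-\delta|V^h|^2+\delta\langle V^h,e\rangle^2\right]d\mu .$$
Since $K\geq\delta$, we have $I_\mu(V^h)\leq P(h)$.

Each of the three terms in $P$ is, up to sign, a nonnegative quadratic form of trace class. By Parseval's identity, its trace is obtained by replacing $V^h$ with $V_x$ and averaging over $x$. Proposition~5.1 and (\ref{E:covariance}) therefore give
$$\hbox{trace}\,P\leq-\kappa+C\varepsilon\leq-\kappa/2 .$$
On the other hand, for each unit vector $v$,
$$\langle V^h,v\rangle^2\leq\|h\|^2\,\Av\,\langle V_x,v\rangle^2\leq\frac Cn\|h\|^2 .$$
Thus $|V^h|^2\leq C\|h\|^2/n$ at every point, and every eigenvalue of $P$ is at least $-C/n$.

It follows that $P$ has at least $\kappa n/(2C)$ negative eigenvalues. On the span of the corresponding eigenvectors, $I_\mu(V^h)<0$ whenever $h\neq0$. In particular $h\mapsto V^h$ is injective there. QED

\section{The pinching constants}
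\label{S:constants}

It remains to choose $\rho_0$, $a$ and $b$ so that $\Theta$ is negative on the range of $\rho$.

\vskip .1in
\noindent
{\bf Lemma~6.1.} {\sl If $\delta=3/10$, $\rho_0=\pi/2$, $a=1/20$ and $b=1$, then $\Theta<0$ on $[\pi/2,r_*]$.}

\vskip .1in
\noindent
Proof: Put $s=\sin(\lambda\pi/2)$ and $\beta=\pi(\lambda-1/2)$. Then $\omega_0=\delta s^2$, and
$$0.758<s<1,\qquad\beta>0.149,\qquad\frac\beta{0.9}>0.166 .$$
For $r\in[\pi/2,r_*]$ let $v=\cos\lambda r$, so that $0\leq v<0.66$. By (\ref{E:Theta}), we must show that
\begin{equation}
\frac{\zeta(r)}\delta-\frac{s^2}{v+a}<2s\sqrt{\frac a{v+a}}. \label{E:goal}
\end{equation}

Let $t=\pi-r\in(0,\pi/2]$. Then $\lambda t=\arcsin v+\beta\geq v+\beta$, and $0\leq\cot t\leq1/t-t/3$. Hence
$$\frac{\zeta(r)}\delta=v+\frac{\sin\lambda r\,\cot t}\lambda\leq v+\frac1{\lambda t}-\frac{\lambda t}{3\delta}\leq v+\frac1{v+\beta}-\frac{v+\beta}{0.9}.$$
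The last expression is less than $1/(v+0.149)-v/9-0.166$. By the Cauchy--Schwarz inequality,
$$\frac1{v+0.149}=\frac{(s+(1-s))^2}{(v+a)+0.099}\leq\frac{s^2}{v+a}+\frac{(1-s)^2}{0.099}<\frac{s^2}{v+a}+0.592 .$$
So the left side of (\ref{E:goal}) is less than $0.426-v/9$, while the right side exceeds $1.516/\sqrt{20v+1}$.

If $v\leq1/2$, the left side is less than $0.426$ and the right side exceeds $0.45$. If $1/2\leq v<0.66$, the left side is less than $0.38$ and the right side exceeds $0.40$. QED

\vskip .1in
\noindent
{\bf Proof of the Main Theorem~1.2:} Make the choices of Lemma~6.1. By continuity there is a universal constant $\kappa>0$ such that $\Theta\leq-\kappa$ on a fixed neighborhood of $[\pi/2,r_*]$. For large $n$, Lemma~3.1 places the range of $\rho$ in this neighborhood. Lemmas~3.1 and 4.1 also give $\eta\geq1/20-C\varepsilon>0$. Now apply Proposition~5.2. QED

\vskip .1in
\noindent
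{\bf Proof of Theorem~1.3:} Let $\rho_0$ be the point of $[\pi/2,r_*]$ nearest to $\min\rho$. It is admissible, and $|\rho-\rho_0|\leq\theta+C\varepsilon$ on $M$. Put
$$u_0=\cos\lambda\rho_0,\qquad b=\frac{\zeta(\rho_0)-2\delta u_0}{\omega_0},\qquad a=1-bu_0 .$$
Then $a$ and $b$ are bounded in terms of $\delta$, and $\eta=1+O(\theta+\varepsilon)$. Since $\omega_0=\delta(1-u_0^2)$, substitution in (\ref{E:Theta}) gives
$$\Theta(\rho_0)=\frac{\delta^2u_0^2}{\omega_0}-\delta+\delta bu_0=\frac\delta{\omega_0}\big(u_0\,\zeta(\rho_0)-\delta\big).$$

We claim that $\zeta(r)\cos\lambda r<\delta$ on $[\pi/2,r_*]$. This is clear at $r=r_*$. For $r<r_*$ we have
$$\zeta(r)\cos\lambda r-\delta=-\lambda\sin\lambda r\cos\lambda r\,(\lambda\tan\lambda r+\cot r),$$
and because $\lambda>1/2$,
$$-\cot r=\frac12\tan\frac r2-\frac12\cot\frac r2<\lambda\tan\lambda r .$$
This proves the claim.

By compactness, $\Theta(\rho_0)\leq-2\kappa$ for some $\kappa>0$ depending only on $\delta$. The Lipschitz constant of $\Theta$ on $(0,r_1]$ is bounded in terms of $\delta$. So if $\theta$ is small and $n$ is large, then $\eta>0$ and $\Theta(\rho)\leq-\kappa$ on $M$, and Proposition~5.2 applies. QED

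\section{Minimal submanifolds of higher dimension}
\label{S:higher}

We now prove Theorem~1.4. Use the fields $V_x$ from the proof of the Main Theorem, and let $\mu$ be the balanced measure of mass $p\,\hbox{vol}(S)$ which \S\ref{S:balanced} associates with $S$. Let $(e_i)$ be an orthonormal tangent frame on $S$, and write $V=V^\top+V^\perp$ along $S$.

The second variation of volume in the direction $V^\perp$ is at most
$$Q(V)=\int_S\Big[\sum_i|\nabla^\perp_{e_i}V^\perp|^2-\delta p\,|V^\perp|^2\Big],$$
where
$$\nabla^\perp_{e_i}V^\perp=(\nabla_{e_i}V)^\perp-A(e_i,V^\top).$$
From (\ref{E:covariance}) we obtain
$$\Av\,|V_x^\top|^2\leq\frac{Cp}n,\qquad\Av\sum_i|A(e_i,V_x^\top)|^2\leq\frac Cn|A|^2,$$
where $|A|$ is the usual Hilbert--Schmidt norm. The proof of Proposition~5.1 also shows that $\Av\sum_i|\nabla_{e_i}V_x|^2\leq Cp$.

Combining these estimates with Proposition~5.1 and the Cauchy--Schwarz inequality gives
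$$\Av\,Q(V_x)\leq\left(-\frac\kappa2+C\sqrt\theta+C\theta\right)p\,\hbox{vol}(S).$$
This is negative when $\theta$ is small, so $S$ is unstable.

Finally, the Gauss equation gives $|A|^2\leq p(p-1)-\hbox{Scal}_S$. If the total scalar curvature is nonnegative, the mean value of $|A|^2$ is at most $p^2\leq\theta pn$. QED

\section{Pointwise pinching}
\label{S:pointwise}

To prove Proposition~1.5 we use the local flexibility theorem of B\"ar and Hanke \cite{BH}, in the following form. Suppose that a smooth metric $g$ satisfies an open condition on its two-jet. Let $g_s$, for $0\leq s\leq1$, be a continuous path of smooth metrics defined near a closed set $Y$, with $g_0=g$. Suppose that each $g_s$ satisfies the same condition and has the same one-jet as $g$ along $Y$. Then some smooth metric on the whole manifold satisfies the condition and agrees with $g_1$ near $Y$.

Let $g$ be the Berger metric on $S^n$ whose Hopf fibers have length $2\pi\tau$. Choose $\tau<1$ so close to one that $g$ is pointwise $\delta$-pinched. A Hopf fiber $Y$ is a closed geodesic, and parallel transport around it rotates the normal space through the angle $2\pi\tau^2$ in each complex line. So $Y$ has no nonzero parallel normal field, and there is a constant $\sigma>0$ such that
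\begin{equation}
\int_Y|V'|^2\geq2\sigma\int_Y|V|^2\quad\hbox{for every normal field }V. \label{E:holonomy}
\end{equation}

Along $Y$, let $R_\sigma$ be the curvature tensor of constant curvature $\sigma$, and put $T=R_\sigma-R$. In Fermi coordinates $(y^0,y^i)$, with $y^0$ measured along $Y$, define
$$h_{00}=-T_{0k0l}\,y^ky^l,\qquad h_{0i}=-\frac23T_{0kil}\,y^ky^l,\qquad h_{ij}=-\frac13T_{ikjl}\,y^ky^l .$$
These formulas do not depend on the normal frame, so they define a tensor $h$ near $Y$, and $h$ vanishes to first order on $Y$. By the usual expansion of a metric in Fermi coordinates, $g_s=g+sh$ has curvature $(1-s)R+sR_\sigma$ along $Y$.

The strictly $\delta$-pinched curvature tensors form an open convex cone. Hence all the $g_s$ are pointwise $\delta$-pinched on one neighborhood of $Y$, and the flexibility theorem gives a pointwise $\delta$-pinched metric on $S^n$ which equals $g_1$ near $Y$.

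For this metric $Y$ is still a geodesic, with the same connection along it, and all sectional curvatures along $Y$ equal $\sigma$. By (\ref{E:holonomy}), $Y$ is stable. QED

\vskip .1in
\noindent
{\bf Remark~8.1.} If $\nabla u$ were negligible, Lemma~4.1 would give $\omega\approx\delta(1-u^2)$, and the proof of Theorem~1.3 would apply for every $\delta>1/4$. The constant $3/10$ is the price of allowing the largest gradient permitted by Lemma~4.2. The restriction to dimension two in Theorem~1.1 has a different origin. For $p\geq3$ the second variation of mass exceeds $I_\mu$ by a term involving the square of the tangential divergence, and we have no estimate showing that this term is small for the fields (\ref{E:fields}).

\end{document}
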